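# The Neretin groups are C\*-simple

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the reduced C\*-algebra of every Neretin group is simple and has a unique trace up to scaling. This strengthens Morando's theorem that the regular representation is factorial. We deduce that the group von Neumann algebra is not amenable, and that minimal actions on unital C\*-algebras have simple reduced crossed products. All results hold for the almost automorphism groups associated with closed regular branch groups.

## Introduction

Let $G$ be a locally compact group. Its left regular representation $\lambda$ generates the reduced C\*-algebra $C_r^*(G)$ and the von Neumann algebra $\mathcal L(G)$. A unitary representation is *tempered* if it is weakly contained in $\lambda$. The group is *C\*-simple* if $C^*_r(G)$ is simple, that is, if every nonzero tempered representation weakly contains $\lambda$.

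Powers [Po75] proved that non-abelian free groups are C\*-simple. A discrete group is now known to be C\*-simple exactly when it acts freely on its Furstenberg boundary [KK17, BKKO17]. Much less is known for non-discrete groups.

- Raum [Ra19] showed that C\*-simple groups are totally disconnected. Suzuki [Su17] gave the first non-discrete examples, using compact open subgroups with large normalizers. Further examples appear in [Ra19, Su22].
- Caprace, Le Boudec and Matte Bon [CLM22] proved that the Neretin groups $\mathcal N_{d,k}$ of tree almost automorphisms [Ne92] act freely on their Furstenberg boundaries. They record as open whether this property characterizes C\*-simplicity for non-discrete groups. Arimoto [Ar24] proved that the crossed product associated with this boundary is simple.
- Morando [Mo25] proved that $\mathcal L(\mathcal N_{d,k})$ is a factor. He records the C\*-simplicity of $\mathcal N_{d,k}$ as an open problem, and asks whether the factor is amenable.

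We settle both questions of [Mo25]. A *trace* on a C\*-algebra means a densely defined lower semicontinuous tracial weight.

**Theorem A** (Theorems 1.11 and 1.14). *For all $d,k\ge2$, the C\*-algebra $C^*_r(\mathcal N_{d,k})$ is simple, and every trace on it is a multiple of the Plancherel trace.*

Uniqueness of the trace implies factoriality, since a nontrivial central projection of $\mathcal L(\mathcal N_{d,k})$ would give a second trace. To our knowledge, these are the first non-discrete compactly generated simple groups shown to be C\*-simple.

**Corollary B** (Corollary 1.15). *The algebra $\mathcal L(\mathcal N_{d,k})$ is a non-amenable factor of type $\mathrm{II}_\infty$.*

Our last result is the analogue of a theorem of [BKKO17] on discrete C\*-simple groups.

**Theorem C** (Theorem 2.2). *Let $\mathcal N_{d,k}$ act continuously on a unital C\*-algebra $\mathcal A$ with no nontrivial invariant closed ideal. Then $\mathcal A\rtimes_r\mathcal N_{d,k}$ is simple.*

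We prove these statements for a larger class, which includes the almost automorphism groups associated with closed regular branch groups [LB17, Section 7].

The difficulty with Powers' averaging is that translating a vector shrinks the compact open subgroup that fixes it. We average instead over unitaries in Hecke algebras of rigid stabilizers, which preserve that subgroup. For this to work, these algebras must act through large matrix blocks. We obtain such blocks in three steps.

1. In a tempered representation, a 3-cycle of balls taken at independent random depths has small matrix coefficients.
2. Symmetric groups of balls therefore act through Young diagrams with no long row or column. This gives large matrix blocks on most balls of a partition.
3. These balls are used to absorb the remaining ones.

Several ingredients come from earlier work. The use of commuting rigid stabilizers follows the discrete case [HO17, LM18]. The estimate in the first step is in the spirit of Herz's majorization principle [He70]. The count in Lemma 1.5, which plays a factorial against an exponential, has precedents in [BCGM12, Ar22, Mo25]. The deduction of non-amenability is a variant of an argument of Lau and Paterson [LP91].

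**Organization of the paper.** Section 1 concerns group algebras. Subsection 1.1 fixes notation and Subsection 1.2 gives a simplicity criterion. The three steps occupy Subsections 1.3–1.5, and Theorem A and Corollary B are deduced in Subsections 1.6 and 1.7. Section 2 treats crossed products.

## 1. Simplicity of Reduced Group C\*-Algebras

### 1.1 Preliminaries

**Balls and partitions.** Fix $d\ge2$ and $k\ge1$. Let $\Sigma=\{1,\dots,d\}$ and $X=\{1,\dots,k\}\times\Sigma^{\mathbb N}$. A *ball of level $m$* is the set of points with a given prefix $iw$, where $w\in\Sigma^m$. Deleting the prefix identifies each ball $B$ with $\Sigma^{\mathbb N}$. We write $B[w]$ for the sub-ball with address $w$, and say that it has *depth* $|w|$ in $B$.

A *partition* is always a partition of $X$ into balls. The cardinalities of partitions are the integers $\ge k$ congruent to $k$ modulo $d-1$. The balls of level $m$ form the partition $P_m$.

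**The groups.** Let $U$ be a closed group of automorphisms of the rooted tree $\Sigma^*$, and let $U(j)$ be the subgroup fixing all words of length $j$. We make two assumptions.

- $U$ is self-similar: if $u\in U$ and $u(wx)=u(w)u_w(x)$, then $u_w\in U$.
- For some $s\ge0$, the group $W=U(s)$ satisfies $W^d\le U$, where $W^d$ acts coordinatewise below the first level.

Every closed regular branch group satisfies both. By induction,
$$U(s+j)=W^{d^j}\qquad(j\ge0).\tag{1.1}$$
Let $F$ be the finite group $U/W$.

Let $G=\mathcal N_{d,k}(U)$ be the group of homeomorphisms of $X$ that map the balls of one partition onto those of another, acting on each by an element of $U$. It is a locally compact group in which $K=U^k$ is compact and open. The subgroups $K_m=U(m)^k$ form a basis at the identity.

The Neretin group is the case $U=\operatorname{Aut}(\Sigma^*)$. **In that case $s=0$, $W=U$, and $F$ is trivial.**

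Every bijection between two partitions is induced by an element of $G$ that only replaces prefixes. We call such an element a *rearrangement*.

Put $G_1=\mathcal N_{d,1}(U)$. For $g\in G_1$ and a ball $B$, let $g_B\in G$ act as $g$ on $B$ and trivially elsewhere. These elements form a closed subgroup $G_B$. For $H\le G_1$ and a partition $P$, we write $H_B=\{h_B\mid h\in H\}$ and $H_P=\prod_{B\in P}H_B$. Then $K_m\le U_{P_m}$, and $W_Q\le W_P$ when $Q$ refines $P$.

For a partition $Q$ with $N$ balls, let $\Lambda_Q\cong U\wr\mathfrak S_N$ be the compact open subgroup generated by $U_Q$ and the rearrangements permuting $Q$. Then
$$\Lambda_Q/W_Q\cong\Gamma_N:=F\wr\mathfrak S_N .$$

Let $\mu$ be a left Haar measure. Each $g\in G$ conjugates $W_P$ to $W_{gP}$ for fine enough $P$, and $\mu(W_P)$ depends only on $|P|$. So $G$ is unimodular. It is not compact, because a ball has an open stabilizer and an infinite orbit.

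**Representations.** For a compact open subgroup $L$, let $p_L$ be its averaging projection. If $\pi$ is a unitary representation of $G$, then $\pi_B(g)=\pi(g_B)$ defines a representation of $G_1$, hence of $C^*(G_1)$. Representations attached to disjoint balls commute, and rearrangements intertwine them.

We say that $g$ *displaces* $B$ if $gB\cap B=\emptyset$. In that case $\pi(G_B)$ commutes with $\pi(g)\pi(G_B)\pi(g)^*$.

**Lemma 1.1.** *Let $S\subset G$ be compact. For all large $m$, every $g\in S\setminus K_m$ displaces at least two balls of $P_m$.*

*Proof.* An element of $K\setminus K_m$ permutes $P_m$ nontrivially. Each element of the compact set $S\setminus K$ displaces some ball, and nearby elements displace the same ball. So finitely many balls suffice, and we take $m$ larger than their levels. ∎

### 1.2 Simplicity Criterion

A finite-dimensional C\*-algebra is *$D$-large* if it is a direct sum of matrix algebras $M_n(\mathbb C)$ with $n\ge D$.

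**Lemma 1.2.** *Let $\mathcal D$ be $D$-large and let $\sigma:\mathcal D\to B(\mathcal H)$ be a $*$-homomorphism. Let $v$ be a unitary such that $\sigma(\mathcal D)$ commutes with $v\sigma(\mathcal D)v^*$. Then, for the Haar probability measure on the unitary group of $\mathcal D$,*
$$\Big\|\int\sigma(u)^*v\,\sigma(u)\,du\Big\|\le \frac1D .$$

*Proof.* The formula $\Phi(a\otimes a')=\sigma(a)v\sigma(a')v^*$ defines a $*$-homomorphism on $\mathcal D\otimes\mathcal D$. The integral equals $\Phi(\int u^*\otimes u\,du)\,v$. By Schur orthogonality, $\int u^*\otimes u\,du$ is the direct sum, over the blocks $M_n(\mathbb C)$, of $1/n$ times the flip of $\mathbb C^n\otimes\mathbb C^n$. ∎

**Proposition 1.3.** *Let $\pi$ be a unitary representation of $G$. Suppose that, for every compact set $S$ and every compact open subgroup $H$, there is an open subgroup $L\le H$ with the following property: for every $\varepsilon>0$, there is a random $L$-fixed unit vector $\eta$ such that*
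$$|\mathbb E\langle\pi(g)\eta,\eta\rangle|\le\varepsilon\qquad(g\in S\setminus L).$$
*Then $\pi$ weakly contains $\lambda$.*

*Proof.* Fix $H$ and normalize $\mu(H)=1$. Let $y\in C_c(G)$ and $x=p_Hyp_H$, and apply the hypothesis to $S=H\cup\operatorname{supp}x$. As $\varepsilon\to0$, with $L$ fixed,
$$\mathbb E\langle\pi(x)\eta,\eta\rangle\to\mu(L)x(e),\qquad \mathbb E\|\pi(p_H)\eta\|^2\to\mu(L).$$
Since $|\langle\pi(x)\eta,\eta\rangle|\le\|\pi(y)\|\,\|\pi(p_H)\eta\|^2$, we obtain
$$|\langle\lambda(y)1_H,1_H\rangle|=|x(e)|\le\|\pi(y)\|.$$
So $\pi$ weakly contains the subrepresentation $L^2(G/H)$ generated by $1_H$. The union of these subspaces is dense in $L^2(G)$. ∎

### 1.3 Random 3-Cycles

Fix a dense sequence $(x_j)$ in $X$. For $h\in G$ and a nonempty clopen set $A$, define
$$\operatorname{rk}_h(A)=\min\{j\mid hx_j\in A\}.$$
This is a locally constant function of $h$. Disjoint sets have distinct ranks, the rank of a union is the minimum of the ranks, and $\operatorname{rk}_{gh}(gA)=\operatorname{rk}_h(A)$.

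Given disjoint balls $\mathbf C=(C_1,C_2,C_3)$, let $\operatorname{Cyc}(\mathbf C)$ be the set of $g\in G$ that are supported in $C_1\cup C_2\cup C_3$ and permute these three balls by a 3-cycle.

**Proposition 1.4.** *Let $B^1,B^2,B^3$ be disjoint balls, $r\ge0$ and $\ell\ge1$. Choose balls $C_a\subset B^a$ independently, each by taking a uniform depth in $\{r+1,\dots,r+\ell\}$ and then a uniform ball of that depth. For every unit vector $\xi$ of a tempered representation $\pi$,*
$$\mathbb E\sup_{g\in\operatorname{Cyc}(\mathbf C)}|\langle\pi(g)\xi,\xi\rangle|\le\frac7{\sqrt\ell}.$$

*Proof.* Let $C^-$ be the parent of a ball $C$, and let $C^+$ be the child of $C^-$ that follows $C$ in the cyclic order. Let $\Omega_{\mathbf C}$ be the set of $h\in G$ such that $\operatorname{rk}_h$ orders $(C_1,C_2,C_3)$ and $(C_1^+,C_2^+,C_3^+)$ in the same way. An element $g\in\operatorname{Cyc}(\mathbf C)$ fixes each $C_a^+$ and permutes the $C_a$ nontrivially. Hence
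$$g\Omega_{\mathbf C}\cap\Omega_{\mathbf C}=\emptyset.$$

Fix $h\in G$. We claim that $\mathbb P(h\notin\Omega_{\mathbf C})\le12/\ell$. Choose independent uniform chains $B^a=B^a_0\supset B^a_1\supset\cdots$, each ball a child of the previous one. We can realize $C_a$ as $B^a_{i_a}$, with independent uniform indices $i_a\in\{r+1,\dots,r+\ell\}$.

Ranks are nondecreasing along a chain. So the sign of $\operatorname{rk}_h(B^1_i)-\operatorname{rk}_h(B^2_j)$ is monotone in each of $i$ and $j$. Its values at $(i,j)$ and $(i-1,j-1)$ therefore differ for at most $2\ell$ of the $\ell^2$ pairs under consideration. Thus $(C_1,C_2)$ and $(C_1^-,C_2^-)$ are ordered differently with probability at most $2/\ell$.

The pair $(C_1^+,C_2^+)$ has the same law and the same parents as $(C_1,C_2)$. So these two pairs are ordered differently with probability at most $4/\ell$. Summing over the three pairs of indices proves the claim.

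Let $\zeta\in L^2(G)$ be a unit vector. For $g\in\operatorname{Cyc}(\mathbf C)$, the vector $1_{\Omega_{\mathbf C}}\zeta$ is orthogonal to its translate by $g$, so
$$|\langle\lambda(g)\zeta,\zeta\rangle|\le2\|1_{G\setminus\Omega_{\mathbf C}}\zeta\|.$$
By Cauchy–Schwarz, Fubini and the claim, the right side has expectation at most $2\sqrt{12/\ell}\le7/\sqrt\ell$.

Finally, choose arbitrary $g_{\mathbf C}\in\operatorname{Cyc}(\mathbf C)$ and scalars $z_{\mathbf C}$ of modulus one. The finite sum $\mathbb E[z_{\mathbf C}\lambda(g_{\mathbf C})]$ is a multiplier of $C_r^*(G)$ with numerical radius at most $7/\sqrt\ell$. The same bound holds for its image under $\pi$. Optimizing over the choices gives the result. ∎

### 1.4 Young Diagrams and Good Vectors

**Wreath products.** The irreducible representations $V_{\mathbf Y}$ of $\Gamma_N$ are indexed by families $\mathbf Y=(Y^\tau)_{\tau\in\widehat F}$ of Young diagrams with $N$ boxes in total [JK81, Chapter 4]. The *weight* of $\mathbf Y$ is $(|Y^\tau|)_\tau$. The weight of a representation $\tau_1\boxtimes\dots\boxtimes\tau_N$ of $F^N$ records how often each $\tau$ occurs. Put $q=|\widehat F|$. We use three standard facts.

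**(W1)** The constituents of $V_{\mathbf Y}|_{F^N}$ are the representations with the same weight as $\mathbf Y$. Each has multiplicity equal to the product of the dimensions of the Specht modules of the $Y^\tau$, which is at most $\sqrt{N!}$.

**(W2)** Suppose that $\mathbf Z$ has $b$ boxes and $\mathbf Z\subset\mathbf Y$ componentwise. Then $V_{\mathbf Y}|_{\Gamma_b\times\Gamma_{N-b}}$ contains $V_{\mathbf Z}\boxtimes V_{\mathbf Y'}$ for some $\mathbf Y'\subset\mathbf Y$, and the weights of $\mathbf Z$ and $\mathbf Y'$ add up to that of $\mathbf Y$. This follows from the branching rule.

**(W3)** Let $t_{ij}=|F|^{-1}\sum_{x\in F}x_ix_j^{-1}(i\,j)$, where $x_i$ is $x$ placed in coordinate $i$. Let $J=\sum_i(\sum_{j<i}t_{ij})^2$. Then $J$ acts on $V_{\mathbf Y}$ by the scalar
$$\sum_{\tau}(\dim\tau)^{-2}\sum_{(a,a')\in Y^\tau}(a-a')^2 .$$

For trivial $F$, (W3) is the Jucys–Murphy formula [OV96]. The general case reduces to it. Indeed, on the isotypic component of $\tau_1\boxtimes\dots\boxtimes\tau_N$, the element $t_{ij}$ vanishes if $\tau_i\ne\tau_j$. Otherwise it acts as $(\dim\tau_i)^{-1}$ times a transposition of the Specht factor, because $|F|^{-1}\sum_x\tau(x)\otimes\tau(x)^{-1}$ is $(\dim\tau)^{-1}$ times the flip.

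**Large blocks.** Let $r\ge s$ and $b=d^r$. The compact open subgroup $U\wr\mathfrak S_b$ of $G_1$, acting on the balls of level $r$, contains $U$ and has quotient $\Gamma_b$. So $U$ acts in every representation of $\Gamma_b$, and $U(r)$ acts through $F^b$. Call a weight *admissible* if some representation $\tau_1\boxtimes\dots\boxtimes\tau_b$ of that weight has a nonzero $U(r)$-fixed vector.

**Lemma 1.5.** *Let $D\ge1$. If $r$ is large enough, every admissible weight is the weight of some $\mathbf Z$ with $\dim V_{\mathbf Z}^U\ge D$.*

*Proof.* Let $V_0=\tau_1\boxtimes\dots\boxtimes\tau_b$ witness the admissibility of $\beta$, and put
$$V=\operatorname{Ind}_{F^b}^{\Gamma_b}V_0=\bigoplus_{\sigma\in\mathfrak S_b}\sigma V_0 .$$
The group $U$ permutes the summands with stabilizer $U(r)$, so its orbits have size at most $(d!)^b$. At least $\prod_\tau\beta_\tau!\ge b!/q^b$ summands are isomorphic to $V_0$ as representations of $F^b$. Each orbit containing one of them carries a nonzero $U$-fixed vector. Hence $\dim V^U\ge b!/(q\,d!)^b$.

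By (W1) and Frobenius reciprocity, the constituents of $V$ have weight $\beta$ and multiplicity at most $\sqrt{b!}$. At most $2^b$ families have weight $\beta$. So some constituent satisfies
$$\dim V_{\mathbf Z}^U\ge\frac{\sqrt{b!}}{(2q\,d!)^b},$$
and the right side tends to infinity with $r$. ∎

Fix $D$, and fix $r$ as in Lemma 1.5. View $\mathbb C\Gamma_b$ as a subalgebra of $C^*(G_1)$ with unit $p_{W^b}$. Inside $p_U\mathbb C\Gamma_bp_U=\bigoplus_{\mathbf Z}\operatorname{End}(V_{\mathbf Z}^U)$, let $\mathcal D$ be the sum of the blocks of size at least $D$. Let $f\le p_U$ be the unit of $\mathcal D$.

**Definition 1.6.** A vector $\eta$ is *good on a ball $B$* if $\pi_B(f)\eta=\eta$. It is then fixed by $U_B$.

We say that $\pi$ *realizes* $(n,n')$ if there are a partition $P$ with $n+n'$ balls and a nonzero $W_P$-fixed vector that is good on $n$ designated balls of $P$. The other $n'$ balls are called *residual*.

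By applying a rearrangement, we may prescribe the partition and the positions of the good balls. We may also declare a good ball residual, or split a residual ball into $d$ residual balls.

**Lemma 1.7.** *Let $\eta$ be a unit vector that is good on each ball of a disjoint family $\mathcal E$. Put $\eta_u=\prod_{E\in\mathcal E}\pi_E(u_E)\eta$, where the $u_E$ are independent Haar unitaries of $\mathcal D$. Then $\eta_u$ is a unit vector, good on each $E\in\mathcal E$. If $g$ displaces some $E\in\mathcal E$, then*
$$|\mathbb E\langle\pi(g)\eta_u,\eta_u\rangle|\le1/D .$$

*Proof.* The first assertion holds because the $\pi_E$ commute. For the second, condition on all unitaries other than $u_E$, and apply Lemma 1.2 with $\sigma=\pi_E$ and $v=\pi(g)$. ∎

**Proposition 1.8.** *For every $\delta>0$, every nonzero tempered representation $\pi$ realizes a pair $(n,n')$ with $n\ge1/\delta$ and $n'\le\delta n$.*

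*Proof.* Fix a small $\varepsilon>0$. Choose a unit vector $\xi$ with open stabilizer. It is $W_{P_m}$-fixed for all large $m$. Put $M=|P_m|$, and let $\ell$ be a large integer.

*Step 1: a random partition.* Independently in each $B\in P_m$, choose a uniform chain $B=B_0\supset B_1\supset\dots\supset B_\ell$, each ball a child of the previous one. Partition $B$ into $B_\ell$ and, for $1\le j\le\ell$, the children of $B_{j-1}$ other than $B_j$. Let $P$ be the resulting partition of $X$. Let $Q$ be obtained by subdividing every ball of $P$ to depth $r$.

Each $B\in P_m$ contains $N_0=b((d-1)\ell+1)$ balls of $Q$, and $N=|Q|=MN_0=b|P|$. These balls have depths $r+1,\dots,r+\ell$ in $B$, with at most $db$ at each depth. By symmetry, a given ball of depth $r+j$ belongs to $Q$ with probability at most $db/d^{r+j}$. Since $db\ell\le2N_0$, this is at most $2N_0$ times its probability under the law of Proposition 1.4.

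*Step 2: a diagram with short rows and columns.* The group $\Gamma_N$ acts on the $W_Q$-fixed vectors, which include $\xi$. Expand $\langle J\xi,\xi\rangle$ into terms $\langle t_{ij}t_{ij'}\xi,\xi\rangle$, each of modulus at most one.

At most $3N^3/M$ triples $(i,j,j')$ have two entries in the same ball of $P_m$. For any other triple $\mathbf C$, the operator $t_{ij}t_{ij'}$ is an average of elements of $\operatorname{Cyc}(\mathbf C)$. Step 1 and Proposition 1.4 give
$$\mathbb E\langle J\xi,\xi\rangle\le\frac{3N^3}M+M^3(2N_0)^3\frac7{\sqrt\ell}=\Big(\frac3M+\frac{56}{\sqrt\ell}\Big)N^3 .$$

Fix chains for which $\langle J\xi,\xi\rangle$ satisfies this bound. Then $\xi$ has a nonzero component of some type $V_{\mathbf Y}$ on which the scalar in (W3) satisfies it too. A row or column of length $a$ in some $Y^\tau$ forces that scalar to be at least $(a-1)^3/(3|F|)$. So, if $M$ and $\ell$ are large enough, all rows and columns of $\mathbf Y$ have length at most $\varepsilon N$.

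The vector $\xi$ is fixed by $U(r)_P\le W_P$, and $U(r)_P$ acts through $F^N$. Hence some constituent of $V_{\mathbf Y}|_{F^N}$ has a nonzero $U(r)_P$-fixed vector. By (W1), the weight of $\mathbf Y$ is a sum $\sum_{B\in P}\beta(B)$ of admissible weights. Let $\mathbf Z_B$ be given by Lemma 1.5 for $\beta(B)$.

*Step 3: extracting the $\mathbf Z_B$.* We maintain a set $R\subset P$ and a family $\mathbf Y'\subset\mathbf Y$ of weight $\sum_{B\in R}\beta(B)$, starting from $R=P$ and $\mathbf Y'=\mathbf Y$.

Call $\tau$ *scarce* if $|Y'^\tau|\le2b\varepsilon N$. If $\tau$ is not scarce, then $Y'^\tau$ is not covered by its first $b-1$ rows and first $b-1$ columns. It therefore contains the $b\times b$ square, and hence every diagram with at most $b$ boxes.

Suppose that some $B\in R$ has $\beta(B)_\tau=0$ for all scarce $\tau$. Then $\mathbf Z_B\subset\mathbf Y'$. We use (W2) to split off $V_{\mathbf Z_B}$ on the balls of $Q$ inside $B$. We remove $B$ from $R$ and replace $\mathbf Y'$ by the remaining family.

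When this process stops, every $B\in R$ contributes to the weight at some scarce $\tau$. Thus
$$|R|\le2qb\varepsilon N=2qb^2\varepsilon|P| .$$

Inside a copy of $V_{\mathbf Y}$ we have found the nonzero subspace $\big(\bigotimes_{B\in P\setminus R}V_{\mathbf Z_B}^U\big)\otimes V_{\mathbf Y'}$. Its vectors are $W_Q$-fixed and good on every $B\in P\setminus R$. So $\pi$ realizes $(|P|-|R|,\,b|R|)$. Since $b$ and $q$ do not depend on $\varepsilon$, it suffices to take $\varepsilon$ small and $M$ large. ∎

### 1.5 Absorbing the Residual Balls

Put $c=d^s(d^{2s+3}-d^{s+2})$, which is a multiple of $d-1$. Let $D_0$ be the order of the automorphism group of the rooted $d$-ary tree of height $3s+3$. Neither depends on $D$. From now on we assume $D>D_0$.

**Lemma 1.9.** *Suppose that $\pi$ realizes $(n+c,n'+d)$, where $n,n'\ge0$ and $n+n'+1\ge k$. Then $\pi$ realizes $(n,n'+1)$, by a vector that is $U_B$-fixed for some residual ball $B$.*

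*Proof.* Let the unit vector $\eta_0$ realize $(n+c,n'+d)$, and let $A_1,\dots,A_d$ be residual balls. Choose a partition $P$ with $n+n'+1$ balls, and a ball $B\in P$. For $i\in\Sigma$ and $w\in\Sigma^{s+1}$, put
$$Z_{i,w}=B[iww],\qquad Z=\bigcup_{i,w}Z_{i,w}.$$
These are $d^{s+2}$ balls of depth $2s+3$ in $B$. Let $\mathcal E$ be the family of balls of depth $3s+3$ contained in $B\setminus Z$. Then $|\mathcal E|=c$.

Take a rearrangement $\theta$ that sends $c$ good balls onto those of $\mathcal E$, each $A_i[w]$ onto $Z_{i,w}$, and the remaining balls onto those of $P\setminus\{B\}$. Put $\eta=\pi(\theta)\eta_0$, and form $\eta_u$ as in Lemma 1.7. Let $L\le U_B$ be the subgroup preserving every ball of $\mathcal E$. Its index is at most $D_0$.

We claim that $L$ fixes $\eta_u$. Let $g\in L$. On each ball $C\subset B\setminus Z$ of depth $2s+3$, the element $g$ acts by an element of $U(s)=W$. By (1.1), $W_C\le U_B$. So $g=g'g''$, where $g'\in\prod_CW_C$ and $g''\in U_B$ is supported in $Z$. The element $g'$ lies in $\prod_{E\in\mathcal E}U_E$, so it fixes $\eta_u$.

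Every ball of depth $2s+2$ in $B$ contains at most one $Z_{i,w}$. It therefore contains a fixed point of $g''$, and is preserved by $g''$. By (1.1),
$$g''\in U(2s+2)_B=\prod_{i,w}W_{B[iw]} .$$
The $(i,w)$ factor of $g''$ has the form $x_{B[iw]}$, with $x\in W$ supported in $w\Sigma^{\mathbb N}$. Then $\theta^{-1}x_{B[iw]}\theta=x_{A_i}$, which fixes $\eta_0$. So $g''$ fixes $\eta$. It commutes with every $\pi_E(u_E)$, and the claim follows.

Every element of $U_B\setminus L$ displaces a ball of $\mathcal E$. Integrating over $U_B$ and using Lemma 1.7, we get
$$\mathbb E\|\pi(p_{U_B})\eta_u\|^2\ge\frac1{D_0}-\frac1D>0 .$$
So $\pi(p_{U_B})\eta_u\neq0$ for some $u$. The operators applied to $\eta$ all come from $G_B$, so the conditions on the other balls of $P$ are preserved. ∎

**Proposition 1.10.** *Let $\pi$ be a nonzero tempered representation and $P$ a partition. There is a $U_P$-fixed unit vector that is good on all balls of $P$ except possibly one.*

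*Proof.* Put $p=|P|$, and take $(n,n')$ from Proposition 1.8 with $\delta$ small. Write $n=p-1+jc+e$ with $1\le e\le c$. Declaring $e$ good balls residual, we realize $(p-1+jc,\,n'+e)$.

Comparing cardinalities of partitions shows that $n'+e\equiv1$ modulo $d-1$. For small $\delta$, we have $j\ge1$ and $n'+e\le1+j(d-1)$. By splitting residual balls, we realize
$$(p-1+jc,\ 1+j(d-1)).$$
Applying Lemma 1.9 $j$ times, we realize $(p-1,1)$ by a vector that is $U$-fixed on the only residual ball. A rearrangement moves the partition to $P$. ∎

### 1.6 Application 1: C\*-Simplicity

**Theorem 1.11.** *The group $G=\mathcal N_{d,k}(U)$ is C\*-simple.*

*Proof.* Let $\pi$ be a nonzero tempered representation. We check the hypothesis of Proposition 1.3. Given $S$ and $H$, choose $m$ as in Lemma 1.1, large enough that $L=K_m\le H$.

Let $D>D_0$ be arbitrary. Take $\eta$ from Proposition 1.10 for the partition $P_m$, and form $\eta_u$ using its $|P_m|-1$ good balls. This vector is fixed by $U_{P_m}$, hence by $L$. Every $g\in S\setminus L$ displaces two balls of $P_m$, and at least one of them is good. By Lemma 1.7,
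$$|\mathbb E\langle\pi(g)\eta_u,\eta_u\rangle|\le1/D\qquad(g\in S\setminus L).$$
Since $L$ does not depend on $D$, Proposition 1.3 applies. ∎

**Corollary 1.12.** *Every nonzero projection of $C^*_r(G)$ has infinite rank in every nonzero tempered representation. In particular, each compact open subgroup fixes an infinite-dimensional subspace of such a representation.*

*Proof.* The representation is faithful on $C_r^*(G)$. If a nonzero projection had finite rank, simplicity would force all of $C_r^*(G)$ to act by compact operators. Then $p_KC^*_r(G)p_K$ would be finite-dimensional. But $K\backslash G/K$ is infinite, as $G$ is not compact. ∎

### 1.7 Application 2: Traces and the Group von Neumann Algebra

Write $p_m=p_{K_m}$. Let $\varphi$ be the Plancherel trace on $\mathcal L(G)$. It is faithful and normal, and $\varphi(p_m\lambda(g))=\varphi(p_m)1_{K_m}(g)$.

**Lemma 1.13.** *Let $\pi$ be tempered, and let $\operatorname{Tr}$ be a normal trace on $\pi(G)''$ that is finite on every $\pi(p_m)$. Let $z\in\pi(G)''$ commute with $\pi(G_B)$ for all balls $B$ of a partition $P$. If $P_m$ refines $P$, then*
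$$\operatorname{Tr}(z\,\pi(p_m)\pi(g))=0\qquad(g\notin K_m).$$

*Proof.* Suppose first that $g$ displaces a ball $E\in P_m$. Put $\mathcal M=\pi_E(G_1)''$ and $\mathcal R=\mathcal M\cap\pi_E(U)'$. The algebra $\mathcal R$ commutes with $z$. It also commutes with $\pi(K_m)$, because $K_m\le U_{P_m}$.

We claim that $\mathcal R$ has no finite type I summand. Decomposing under the compact group $U$ shows that $\mathcal R$ is a direct product of corners $\pi_E(e)\mathcal M\pi_E(e)$, where $e$ is a minimal projection of $C^*(U)\subset C^*_r(G_1)$. The representation $\pi_E$ is tempered, being a restriction to a closed subgroup. A finite type I summand would thus give a nonzero finite-dimensional representation of some $eC^*_r(G_1)e$. Then $e$ would have finite rank in an irreducible representation of $C_r^*(G_1)$, contradicting Corollary 1.12 for $G_1$.

Consequently $\mathcal R$ contains a unital copy of $M_D(\mathbb C)$ for every $D$. For a unitary $u$ in this copy,
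$$\operatorname{Tr}(z\pi(p_m)\pi(g))=\operatorname{Tr}(z\pi(p_m)u^*\pi(g)u).$$
Averaging over $u$ and applying Lemma 1.2 bounds this quantity by $\|z\|\operatorname{Tr}(\pi(p_m))/D$. So it vanishes.

For general $g\notin K_m$, apply Lemma 1.1 to the compact set $K_mg$. For large $m'$, each of its elements displaces a ball of $P_{m'}$. Since $\pi(p_m)\pi(g)$ is an average of operators $\pi(p_{m'})\pi(hg)$ with $h\in K_m$, the first case applies. ∎

**Theorem 1.14.** *Every trace on $C^*_r(G)$ is a multiple of $\varphi$.*

*Proof.* A trace $\operatorname{Tr}$ is finite on projections. It extends to a normal trace on the von Neumann algebra of its GNS representation [Di77, Chapter 6]. By Lemma 1.13 with $z=1$, it is proportional to $\varphi$ on each corner $p_mC^*_r(G)p_m$. The corners increase, so the constant does not depend on $m$. Finally, $(p_m)$ is an approximate unit, so lower semicontinuity gives, for $a\ge0$,
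$$\operatorname{Tr}(a)=\sup_m\operatorname{Tr}(a^{1/2}p_ma^{1/2})=\sup_m\operatorname{Tr}(p_map_m).\qquad∎$$

**Corollary 1.15.** *The algebra $\mathcal L(G)$ is a non-amenable factor. It has type $\mathrm{II}_\infty$ if $G$ is not discrete.*

*Proof.* Let $z\in\mathcal L(G)$ commute with $\lambda(G_B)$ for all balls $B$ of some partition. For large $m$, it commutes with $p_m$. Choose $a_m\in\mathbb C$ so that $y=(z-a_m)p_m$ has trace zero. By Lemma 1.13, $\varphi(y\lambda(g))=0$ for every $g\in G$. By normality, $\varphi(yy^*)=0$, so $zp_m=a_mp_m$. As $p_m$ increases to $1$, the element $z$ is scalar. In particular, $\mathcal L(G)$ is a factor.

Suppose that $\Phi:B(L^2(G))\to\mathcal L(G)$ is a conditional expectation. Fix $x\in X$. For a clopen set $A$, let $q_A$ be multiplication by the indicator function of $\{h\mid hx\in A\}$. Since $\Phi$ is $\mathcal L(G)$-bimodular,
$$\lambda(g)\Phi(q_A)\lambda(g)^*=\Phi(q_{gA}).$$
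The set $A$ is preserved by $G_B$ for all balls $B$ of a fine partition. By the first paragraph, $\Phi(q_A)$ is a scalar $\nu(A)$.

Then $\nu$ is a $G$-invariant finitely additive probability measure on the clopen sets. All balls of positive level lie in one $G$-orbit, and each is a disjoint union of $d$ others. So they all have measure zero, which is absurd.

Thus $\mathcal L(G)$ is a non-amenable semifinite factor, and so has type II. The trace $\varphi$ is infinite when $G$ is not discrete. ∎

**Remark.**

1. Morando's finer statement $\mathcal L(\mathcal O_{d,k})'\cap\mathcal L(\mathcal N_{d,k})=\mathbb C$, for the amenable subgroup of local isometries, is neither used nor reproved here.
2. Our argument needs large symmetric groups of mutually conjugate balls. It does not cover the coloured Neretin groups [Le19] with intransitive local action. It also does not decide whether a free Furstenberg boundary implies C\*-simplicity for all locally compact groups.

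## 2. Simplicity of Crossed Products

### 2.1 Preliminaries

Let $\alpha$ be a point-norm continuous action of $G=\mathcal N_{d,k}(U)$ on a unital C\*-algebra $\mathcal A\subset B(\mathcal K)$. The reduced crossed product $\mathcal B=\mathcal A\rtimes_rG$ acts on $L^2(G,\mathcal K)$ through
$$(a\zeta)(h)=\alpha_{h^{-1}}(a)\zeta(h),\qquad(\lambda_g\zeta)(h)=\zeta(g^{-1}h).$$
A function $x\in C_c(G,\mathcal A)$ acts as $\int x(g)\lambda_g\,d\mu(g)$. The algebra $\mathcal B$ contains $C^*_r(G)$, and $(p_m)$ is an approximate unit for $\mathcal B$.

For a compact open subgroup $L$, define an isometry $V_L:\mathcal K\to L^2(G,\mathcal K)$ by $V_L\zeta=\mu(L)^{-1/2}1_L\otimes\zeta$. For $x\in p_L\mathcal Bp_L$, put
$$\mathsf E(x)=\mu(L)^{-1}V_L^*xV_L .$$
If moreover $x\in C_c(G,\mathcal A)$, then $\mathsf E(x)=x(e)$. By density, $\mathsf E$ takes values in $\mathcal A$ and does not depend on $L$. It is positive, and has norm at most $\mu(L)^{-1}$ on $p_L\mathcal Bp_L$. Since $G$ is unimodular,
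$$\mathsf E(a^*\lambda_gx\lambda_g^*a)=a^*\alpha_g(\mathsf E(x))a\tag{2.1}$$
whenever $g\in G$ and $a\in\mathcal A$ has open stabilizer. Such elements $a$ are dense in $\mathcal A$.

### 2.2 Compression by Large Compact Subgroups

**Lemma 2.1.** *Let $S\subset G$ be compact, let $m$ be as in Lemma 1.1, and let $\varepsilon>0$. There is a compact open subgroup $\Lambda\ge K_m$ such that*
$$\|p_\Lambda a\lambda_gp_\Lambda\|\le\varepsilon\|a\|\qquad(a\in\mathcal A,\ g\in S\setminus K_m).$$

*Proof.* Let $Q$ be a partition and $\Lambda=\Lambda_Q$. Let $A_1,A_2$ be disjoint unions of $n(A_1)$ and $n(A_2)$ balls of $Q$, and put
$$\Omega(A_1,A_2)=\{h\in G\mid\operatorname{rk}_h(A_1)<\operatorname{rk}_h(A_2)\}.$$
As $h$ ranges over a coset $\Lambda h_0$, the order that $\operatorname{rk}_h$ induces on $Q$ is uniformly distributed. Hence
$$\|1_{\Omega(A_1,A_2)}p_\Lambda\|^2=\frac{n(A_1)}{n(A_1)+n(A_2)}.$$

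Write $\Omega=\Omega(A_1,A_2)$. Its complement is $\Omega(A_2,A_1)$, and $g\Omega=\Omega(gA_1,gA_2)$. Also $a\lambda_g=a\lambda_g1_{G\setminus\Omega}+1_{g\Omega}\,a\lambda_g$. If $gA_1$ and $gA_2$ are also unions of balls of $Q$, it follows that
$$\|p_\Lambda a\lambda_gp_\Lambda\|\le\|a\|\left(\sqrt{\frac{n(A_2)}{n(A_1)}}+\sqrt{\frac{n(gA_1)}{n(gA_2)}}\right).\tag{2.2}$$

We now choose $Q$. Let $t:X\to\mathbb N$ be constant on each ball of $P_m$, with distinct values on distinct balls. For $R\in\mathbb N$, let $\nu_R$ be the measure giving mass $d^{Rt(B)-j}$ to each ball $B$ of level $j\ge m$. We take for $Q$ the partition into balls of level at least $m$ and mass $d^{-R'}$, with $R'$ large. It subdivides each ball of $P_m$ uniformly, so $K_m\le\Lambda_Q$. It therefore suffices to treat finitely many $g\in S\setminus K_m$, one in each coset of $K_m$.

For such a $g$, the function $t\circ g-t$ is not identically zero. It is nonpositive where $t$ is maximal and nonnegative where $t$ is minimal, so it is not constant. Choose small balls $B_1,B_2$ on which it is constant, with a smaller value on $B_1$, and on which $g$ acts by similarities. There is $\gamma>0$, independent of $R$, such that all balls $A_i\subset B_i$ satisfy
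$$\frac{\nu_R(gA_1)}{\nu_R(gA_2)}\le\gamma\,d^{-R}\,\frac{\nu_R(A_1)}{\nu_R(A_2)} .$$

Choose $j$ with $d^{-j}\le\varepsilon^2/4$. Then choose $R$ with $\gamma d^{j-R}\le\varepsilon^2/4$ for all the finitely many $g$. For each $g$, choose $A_1,A_2$ with $\nu_R(A_1)=d^j\nu_R(A_2)$. Finally, take $R'$ so large that all the $A_i$ and $gA_i$ are unions of balls of $Q$. On such unions $n(\cdot)$ is proportional to $\nu_R$, so (2.2) gives the result. ∎

### 2.3 Simplicity Theorem for Crossed Products

**Theorem 2.2.** *If $\mathcal A$ has no nontrivial $G$-invariant closed ideal, then $\mathcal A\rtimes_rG$ is simple.*

*Proof.* Let $\Pi$ be a nonzero nondegenerate representation of $\mathcal B$, extended to multipliers. Suppose that its kernel $I$ contains some $y_0\ne0$.

The ranges of the operators $\lambda_gV_L$ span a dense subspace, so $y_0\lambda_gV_L\ne0$ for some $g$ and $L$. Then $y_1=p_L\lambda_g^*y_0^*y_0\lambda_gp_L$ lies in $I$, and $\mathsf E(y_1)$ is positive and nonzero. By the hypothesis on $\mathcal A$, there are finitely many $g_i\in G$ and $a_i\in\mathcal A$ with
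$$\sum_ia_i^*\alpha_{g_i}(\mathsf E(y_1))a_i\ge1 .$$
After scaling and approximating, we may assume that the $a_i$ have open stabilizers. By (2.1), there are a compact open subgroup $H$ and an element $y\in I\cap p_H\mathcal Bp_H$ with $\mathsf E(y)\ge1$.

Choose $x\in C_c(G,\mathcal A)$ with $x=p_Hxp_H$ and $\|x-y\|\le\mu(H)/4$. Then
$$\operatorname{Re}x(e)\ge\tfrac34,\qquad\|\Pi(x)\|\le\tfrac14\mu(H).$$
Put $S=H\cup\operatorname{supp}x$, and fix $m$ as in Lemma 1.1 with $K_m\le H$.

Given $\varepsilon>0$, take $\Lambda$ from Lemma 2.1. The restriction of $\Pi$ to $C^*_r(G)$ is nonzero, hence faithful by Theorem 1.11. So there is a unit vector $\eta$ in the range of $\Pi(p_\Lambda)$. Splitting the integrals over $K_m$ and $S\setminus K_m$, we get
$$\operatorname{Re}\langle\Pi(x)\eta,\eta\rangle\ge\tfrac34\mu(K_m)-\varepsilon\|x\|_1,\qquad\|\Pi(p_H)\eta\|^2\le\frac{\mu(K_m)}{\mu(H)}+\varepsilon .$$
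On the other hand, $|\langle\Pi(x)\eta,\eta\rangle|\le\frac14\mu(H)\|\Pi(p_H)\eta\|^2$. Letting $\varepsilon\to0$ gives $\frac34\mu(K_m)\le\frac14\mu(K_m)$, a contradiction. ∎
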